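\documentclass[a4paper,12pt]{amsart}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{ques}[thm]{Problem}
\newtheorem{rem}[thm]{Remark}
\newtheorem{ex}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\m}{\mathfrak{m}}
\newcommand{\rk}{\operatorname{rk}}

\begin{document}
\title{Neighbourly embeddings of surfaces in asymptotically optimal dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A submanifold of a Euclidean space is $k$-neighbourly if any $k$ of its points are cut out by a supporting hyperplane.
A problem of Perles asks for the least ambient dimension in which this is possible.
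We answer it asymptotically in dimension two:
every connected surface, whatever its genus and whether or not it is compact or orientable,
has a smooth $k$-neighbourly embedding in dimension at most $4k+5\sqrt{k}+5$.
The coefficient $4$ is optimal for each surface.
\end{abstract}

\maketitle

\section{Introduction}
Let $M$ be a manifold of positive dimension and $\iota:M\to\R^N$ an embedding.
An affine function which is non-negative on $\iota(M)$ has a zero locus in $M$,
and one may ask which finite sets arise as such loci.
We call $\iota$ \emph{$k$-neighbourly} if every set of $k$ points does.
The zero locus of a sum of non-negative functions is the intersection of their zero loci,
so every smaller set then arises as well.
Let $\delta(M,k)$ be the least $N$ for which a $k$-neighbourly embedding exists.

The obvious construction is efficient for curves but not for surfaces.
\begin{ex}
The points $\theta_1,\ldots,\theta_k$ of the circle form the zero locus of $\prod_i(1-\cos(\theta-\theta_i))$.
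Hence the curve $(\cos\theta,\sin\theta,\ldots,\cos k\theta,\sin k\theta)$ is $k$-neighbourly, and $\delta(S^1,k)\le 2k$.

In the same way, points $z_1,\ldots,z_k\in S^2$ form the zero locus of $\prod_i(1-\langle z,z_i\rangle)$.
However, the polynomials of degree at most $k$ on $S^2$ form a space of dimension $(k+1)^2$,
and we only obtain $\delta(S^2,k)\le k^2+2k$.
\end{ex}

Following Vassiliev \cite{V}, we write $\delta(n,k)$ for the maximum of $\delta(M,k)$ over all connected $n$-manifolds $M$.
According to \cite{V}, Perles raised the following question in the 1970s.
\begin{ques}
Estimate $\delta(n,k)$.
\end{ques}
The version studied by Kalai and Wigderson \cite{KW} (see also \cite[\S 4.5]{LR}) asks for the minimum over $M$,
which is $\delta(\R^n,k)$.
They proved $\delta(\R^n,k)\le 2k(k-1)n$ for $k\ge2$.
Since every surface embeds in $\R^4$, this gives $\delta(2,k)\le 8k(k-1)$.
We know of no subquadratic upper bound in the literature.
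In the other direction, Vassiliev \cite{V} gave topological lower bounds for a stable variant of the problem,
and a theorem of Cohen and Handel \cite{CH} implies that every surface needs about $4k$ dimensions.

The main result of this note is that about $4k$ dimensions also suffice, with an error term which does not depend on the surface.
Let $\alpha(k)$ be the number of ones in the binary expansion of $k$.
\begin{thm}[Proposition \ref{lower}, Theorem \ref{main}]
For every connected surface $M$ and every $k\ge1$,
\[
4k-\alpha(k)\le \delta(M,k)\le 4k+5\sqrt{k}+5 .
\]
Moreover, $4k\le\delta(2,k)\le 4k+5\sqrt{k}+5$.
\end{thm}
Thus both versions of Perles' problem have the asymptotic answer $4k$ in dimension two.
This is less than a count of parameters would suggest:
a $k$-neighbourly surface admits no affine relation among $2k$ points,
and $2k$ weighted points on a surface depend on $6k$ parameters.

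We use an idea of Buczy\'nski, Januszkiewicz, Jelisiejew and Micha\l ek \cite{BJJM}.
To construct maps under which any $k$ points of a ball are linearly independent,
they shrink the ball and count the finite Gorenstein schemes supported at its centre.
Two difficulties arise in our setting.
First, neighbourliness is a positivity condition, which involves arbitrarily many points.
We reduce it to a rank condition by an argument of Eisenbud and Levine \cite{EL}.
Secondly, a surface with handles cannot be shrunk to a smooth point.
Instead, we shrink a single surface of infinite genus, which contains all connected open surfaces,
to the origin of the singular space $\{(x,u,v)\mid uv=0\}/\pm1$.
The count at this singular point is carried out in \S\ref{sec:planes}.

In this note, surfaces are smooth and second countable, and may have boundary.
A connected surface without boundary is called closed if it is compact and open otherwise.
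Embeddings are smooth but need not be proper.

\section{Criteria for neighbourliness}
We first record the obstructions. They are of the type used in \cite{CH,V}, and apply to continuous maps as well.
\begin{prop}\label{lower}
Let $M$ be a surface and $\iota:M\to\R^N$ a $k$-neighbourly embedding.
\begin{enumerate}
\item For any $2k+1$ distinct points $z_i\in M$, the vectors $(1,\iota(z_i))\in\R^{N+1}$ are linearly independent.
\item $N\ge 4k-\alpha(k)$.
\item If $M$ contains $k$ disjoint M\"obius bands, then $N\ge 4k$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A non-trivial relation $\sum c_i(1,\iota(z_i))=0$ has coefficients of both signs.
We may assume that $S=\{z_i\mid c_i<0\}$ has at most $k$ elements.
If $\ell$ is an affine function such that $\ell\circ\iota\ge0$ has zero locus $S$,
then $\sum c_i\ell(\iota(z_i))>0$, which contradicts the relation.

(2) Cohen and Handel \cite{CH} proved that a continuous map $\R^2\to\R^d$
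taking any $j$ distinct points to linearly independent vectors must have $d\ge 2j-\alpha(j)$.
Apply this to a disc in $M$ with $j=2k+1$ and $d=N+1$.

(3) Let $X_i$ be the projectivisation of the restriction of $TM$ to the core circle of the $i$-th band.
Let $L_i\to X_i$ be the tautological line bundle and $w_i=w_1(L_i)$.
Then $w_i^2=w_1(TM)w_i\ne0$.
A line $\R\xi\in X_i$ with $|\xi|=1$ determines the pair of points $\exp(\pm\epsilon\xi)$ in the band, for a fixed small $\epsilon>0$.
These $k$ pairs and one further fixed point give, by (1), a subbundle
$\R^{k+1}\oplus L_1\oplus\cdots\oplus L_k$ of the trivial bundle $\R^{N+1}$ over $\prod X_i$.
Its complement has rank $N-2k$ and total Stiefel--Whitney class $\prod(1+w_i+w_i^2)$, which is non-zero in degree $2k$.
Hence $N-2k\ge2k$.
\end{proof}

We turn to a sufficient condition.
Let $P_d$ be the space of real polynomials of degree at most $d$ on $\R^3$,
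and $P_d^+$ the subspace of even ones, that is, those with $f(-z)=f(z)$.
Let $Y\subset\R^3\setminus\{0\}$ be a bounded embedded surface without boundary such that $Y=-Y$.
Even polynomials define functions on the surface $Y/\pm1$.
We say a subspace $V\subset P^+_{8k}$ is \emph{$k$-supporting on $Y$} if,
for every $g\in P^+_{8k}$ and every $S\subset Y$ with $|S|\le k$, there is $f\in V$ with
\[
f\ge g \text{ on } Y,\qquad f=g\text{ on } S .
\]

\begin{prop}\label{sufficient}
Suppose that $V$ is $k$-supporting on $Y$ and is spanned by $f_1,\ldots,f_N$. Put $Z=Y/\pm1$.
\begin{enumerate}
\item $\delta(Z,k)\le N$.
\item If $M$ is a closed surface, $o\in M$, and $M\setminus\{o\}$ embeds in $Z$, then $\delta(M,k)\le N+2$.
\end{enumerate}
\end{prop}
\begin{proof}
For $S\subset Z$ with $|S|\le k$, put
\[
q_S(z)=\prod_{\pm s\in S}|z-s|^2|z+s|^2\in P^+_{4k}.
\]
On $Z$, this function is non-negative, has zero locus $S$, and has positive definite Hessian at each point of $S$.
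Constants and quadratic forms realise every $1$-jet at a given point of $Z$.
Multiplying them by the functions $q_{S\setminus\{s\}}$, we see that $P^+_{4k}$ realises any collection of $1$-jets at the points of $S$.
The same is true of $V$, because functions $f$ and $g$ as in the definition have the same $1$-jets on $S$.

(1) By the last observation, $\iota=(f_1,\ldots,f_N)$ is an immersion of $Z$.
Taking $g=q_S$, we obtain $f_S\in V$ with $f_S\ge q_S$ and with zero locus $S$.
If $\iota(z_n)\to\iota(z)$, then $0\le q_{\{z\}}(z_n)\le f_{\{z\}}(z_n)\to0$, so $z_n\to z$ in $Z$.
Thus $\iota$ is a $k$-neighbourly embedding.

(2) Regard $M\setminus\{o\}$ as an open subset of $Z$.
Choose a smooth function $\phi\ge0$ on $M$ which vanishes only at $o$,
and does so fast enough that each $\phi f_i$ extends smoothly by zero.
Let $t_1,t_2$ be smooth functions on $M$ which are local coordinates at $o$.
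Then
\[
\iota=(\phi f_1,\ldots,\phi f_N,t_1,t_2):M\to\R^{N+2}
\]
is an immersion.
Let $S\subset M$ with $|S|\le k$.
If $o\in S$, the non-negative function $\phi f_{S\setminus\{o\}}$ has zero locus $S$.
If $o\notin S$, choose $g_0\in P^+_{4k}$ with the same $1$-jets on $S$ as $-1/\phi$.
For a large constant $c$, the polynomial $g=g_0+cq_S$ satisfies $1/\phi+g>0$ on $M\setminus(S\cup\{o\})$.
Indeed, this holds near $S$ by the property of the Hessians,
near $o$ since $g_0$ is bounded and $1/\phi\to\infty$, and elsewhere by compactness.
Take $f\in V$ with $f\ge g$ and $f=g$ on $S$.
Then $1+\phi f$ is an affine function of $\iota$ which is non-negative and has zero locus $S$.
The case $|S|=1$ shows that $\iota$ is injective, so it is a $k$-neighbourly embedding.
\end{proof}

We shall verify the supporting property in a dual form. For $S\subset Y$, put
\[
C(Y,S)=\{f\in P^+_{8k}\mid f\ge0\text{ on }Y,\ f=0\text{ on }S\}.
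\]
\begin{lem}\label{dual}
If $V$ is not $k$-supporting on $Y$, there are a set $S\subset Y$ with $|S|=k$ and a non-zero linear functional on $P^+_{8k}$
which vanishes on $V$ and is non-negative on $C(Y,S)$.
\end{lem}
\begin{proof}
By assumption, the convex cone $V-C(Y,S)$ is a proper subset of $P^+_{8k}$ for some $S$ with $|S|\le k$.
This remains true when $S$ is enlarged to $k$ points.
A convex cone which is a proper subset of a finite dimensional space lies in a half-space $\{F\le0\}$ with $F\neq0$,
and such an $F$ has the required properties.
\end{proof}

\section{Functionals on a pair of planes}\label{sec:planes}
Let $\F$ be $\R$ or $\C$, and put
\[
B=\F[x,u,v]/(uv),\qquad \m=(x,u,v).
\]
Set $e_b=u^b$ for $b\ge0$ and $e_b=v^{-b}$ for $b\le0$.
The monomials $x^ae_b$ with $a\ge0$ and $b\in\Z$ form a basis of $B$.
We have $e_ie_j=e_{i+j}$ if $ij\ge0$, and $e_ie_j=0$ otherwise.

A \emph{local functional} is a linear map $F:B\to\F$ which vanishes on a power of $\m$.
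It is \emph{even} if it vanishes on all monomials of odd degree.
For $g\in B$, define $gF$ by $(gF)(f)=F(gf)$.
The radical of the symmetric form $\langle f,g\rangle=F(fg)$ is an ideal.
The quotient $A_F$ of $B$ by this ideal is a finite dimensional algebra with a non-degenerate form,
on which $x,u,v$ act as commuting, nilpotent, self-adjoint operators.
We put $\rk F=\dim A_F$.
Note that $\rk(gF)$ is the rank of multiplication by $g$ on $A_F$.
The same terms are used for the ring $\F[x,u]=B/(v)$.

We first show that a real local functional with few negative squares has small rank.
The use of a maximal isotropic ideal is due to Eisenbud and Levine \cite{EL}.
\begin{prop}\label{rank}
Let $F$ be a real local functional on $B$.
If the form $F(fg)$ has no negative definite subspace of dimension greater than $\kappa$, then
\[
\rk F\le 2\kappa+2\sqrt{\kappa}+1 .
\]
\end{prop}
\begin{proof}
Let $J$ be maximal among the totally isotropic ideals of $A_F$, and put $l=\dim J$.
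As the form on $A_F$ is non-degenerate, $l\le\kappa$.
The orthogonal complement $J^\perp$ is an ideal, and $Q=J^\perp/J$ inherits a form for which $B$ acts by self-adjoint operators.
We claim that $\m Q=0$.
Otherwise, take $j\ge1$ with $\m^jQ\ne0$ and $\m^{j+1}Q=0$.
Then $\langle\m^jQ,\m^jQ\rangle=\langle\m^{2j}Q,Q\rangle=0$, so the preimage of $\m^jQ$ is a totally isotropic ideal larger than $J$,
which is impossible.

Let $I\subset B$ be the preimage of $J^\perp$. It has colength $l$, and $Q$ is a quotient of $I/\m I$.
Since $\rk F=2l+\dim Q$, it is enough to generate $I$ by at most $2\sqrt l+1$ elements.
By taking a Gr\"obner basis of the preimage of $I$ in $\R[x,u,v]$, which contains the monomial $uv$,
we may assume that $I$ is a monomial ideal.

Let $\lambda_b$ be the least $a$ with $x^ae_b\in I$. Then $\sum_b\lambda_b=l$,
and the sequences $\lambda_0,\lambda_1,\ldots$ and $\lambda_0,\lambda_{-1},\ldots$ are non-increasing and eventually zero.
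Let $d_+$ and $d_-$ be their numbers of strict descents.
The ideal $I$ is generated by $x^{\lambda_0}$ together with one monomial for each descent.
The first sequence takes $d_+$ distinct positive values, so
\[
\frac{\lambda_0}{2}+\sum_{b>0}\lambda_b\ge \frac{d_+}{2}+\frac{d_+(d_+-1)}{2}=\frac{d_+^2}{2}.
\]
Adding the analogous inequality for $d_-$, we get $l\ge(d_+^2+d_-^2)/2\ge(d_++d_-)^2/4$, as required.
\end{proof}

For the rest of this section, $\F=\C$ and an integer $d\ge0$ is fixed.
The even functionals which vanish on $\m^{d+1}$ form a finite dimensional space,
and those of rank at most $K$ form a closed algebraic cone $\Sigma(d,K)$ in it.
To estimate its dimension, we begin with a single plane, where the usual orbit count for commuting varieties applies.

\begin{lem}\label{plane}
The even functionals on $\C[x,u]$ which vanish on $(x,u)^{d+1}$ and have rank $r$ form a constructible set of dimension at most $r$.
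\end{lem}
\begin{proof}
For such a functional $G$, the algebra $A_G$ is the orthogonal sum of its even and odd parts.
It suffices to treat those $G$ for which these have given dimensions $r_0$ and $r_1$.
Fix an orthogonal sum $A=A_0\oplus A_1$ of non-degenerate quadratic spaces of these dimensions.
Let $H=O(A_0)\times O(A_1)$, with Lie algebra $\mathfrak h$,
and let $\mathfrak p$ be the space of self-adjoint operators on $A$ which exchange the two summands.
Then $\dim\mathfrak p=r_0r_1$.
Let $\mathcal T$ be the variety of triples $(X,U,e)\in\mathfrak p\times\mathfrak p\times A_0$
such that $U$ is nilpotent, $XU=UX$, and $\C[X,U]e=A$.
Each of our functionals has the form
\[
G(f)=\langle f(X,U)e,e\rangle\qquad(\deg f\le d)
\]
for some triple in $\mathcal T$.
The right hand side is $H$-invariant, and $H$ acts freely on $\mathcal T$ because $e$ is cyclic.
So the dimension in question is at most $\dim\mathcal T-\dim H$.

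The sum $\mathfrak h\oplus\mathfrak p$ is the orthogonal Lie algebra of the form obtained by reversing the sign on $A_1$,
decomposed into the eigenspaces of an involution.
By Kostant and Rallis \cite{KR}, $H$ has only finitely many orbits of nilpotent elements in $\mathfrak p$.
The maps $\operatorname{ad}U:\mathfrak h\to\mathfrak p$ and $\operatorname{ad}U:\mathfrak p\to\mathfrak h$
are adjoint up to sign for the trace form, so they have the same rank. Thus
\[
\dim (H\cdot U)+\dim\{X\in\mathfrak p\mid XU=UX\}=\dim\mathfrak p ,
\]
and $\dim\mathcal T\le r_0r_1+r_0$. With $s=r_0-r_1$, we obtain
\[
\dim\mathcal T-\dim H\le r_0r_1+r_0-\binom{r_0}{2}-\binom{r_1}{2}=r-\frac{s(s-1)}{2}\le r.\qedhere
\]
\end{proof}

\begin{prop}\label{dimension}
For every $K\ge1$, we have $\dim\Sigma(d,K)\le K+\sqrt K+\frac12$.
\end{prop}
\begin{proof}
We use the coordinates $F_{a,b}=F(x^ae_b)$, which vanish unless $a+b$ is even and $a+|b|\le d$.
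Let $n_b(F)$ be the least $n\ge 0$ such that $F_{a,b}=0$ for all $a\ge n$.
It is the rank of the Hankel matrix $(F_{a+a',b})_{a,a'\ge0}$.

Fix an integer $t\ge1$, and consider the projection
\[
\pi(F)=(u^{2t}F,\ v^{2t}F),
\]
which records the coordinates with $|b|\ge2t$. The integers
\[
R=\rk(u^{2t}F)+\rk(v^{2t}F),\qquad R'=\rk(u^{2t+1}F)+\rk(v^{2t+1}F)
\]
depend only on $\pi(F)$.
We estimate the image and the fibres of $\pi$ on the part of $\Sigma(d,K)$ where $R$ and $R'$ take given values.

The components of $\pi(F)$ are even local functionals on $\C[x,u]$ and $\C[x,v]$.
So the image has dimension at most $R$ by Lemma \ref{plane}.
Since $uv=0$ on $A_F$, we have
\begin{equation}\label{uv}
\rk(uF)+\rk(vF)\le\rk F\le K .
\end{equation}
The difference $R-R'$ is the total number of Jordan blocks of $u$ and of $v$ on $A_F$ of size greater than $2t$.
Each of them contributes at least $2t$ to the left hand side of \eqref{uv}. Hence
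\begin{equation}\label{jordan}
R-R'\le K/(2t).
\end{equation}

Let $\Phi$ be a fibre of $\pi$ in $\Sigma(d,K)$.
It is a closed subvariety of the affine space $E$ whose coordinates are the $F_{a,b}$ with $|b|<2t$.
Put
\[
\omega(b)=\max(2t-|b|,0)^2,\qquad (\tau\cdot F)_{a,b}=\tau^{\omega(b)}F_{a,b}\quad(\tau\in\C^*).
\]
This action does not change $\pi(F)$, and it has positive weights on $E$.
Let $\Phi_0$ be the fibre over $\tau=0$ of the closure of $\{(\tau,\tau\cdot F)\mid\tau\in\C^*,F\in\Phi\}$ in $\C\times E$.
Every component of the closure contains the origin and dominates $\C$, so $\dim\Phi_0=\dim\Phi$.
Each $G\in\Phi_0$ is a limit of functionals $G^{(\nu)}=\tau_\nu\cdot F^{(\nu)}$ with $\tau_\nu\to0$ and $F^{(\nu)}\in\Phi$.
We claim that
\begin{equation}\label{rows}
\sum_{|b|<2t,\ b\text{ even}}n_b(G)\le K-R,\qquad
\sum_{|b|<2t,\ b\text{ odd}}n_b(G)\le K-R'.
\end{equation}

Take the matrix of the form $F^{(\nu)}(fg)$ in the basis $\tau_\nu^{\omega(2i)/2}x^ae_i$.
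Its entry at $((a,i),(a',j))$ is zero when $ij<0$, and is otherwise
\[
\tau_\nu^{(\omega(2i)+\omega(2j))/2-\omega(i+j)}\,G^{(\nu)}_{a+a',\,i+j}.
\]
The function $\omega$ is convex on each of the half-lines $b\ge0$ and $b\le0$,
and on these it is affine only along intervals where $|b|\ge2t$.
So the exponent is non-negative, and it vanishes exactly when $i=j$, or $i,j\ge t$, or $i,j\le-t$.
The matrices, whose non-zero entries lie in a fixed finite range, therefore converge to a block diagonal matrix.
The blocks are the Hankel matrices $(G_{a+a',2i})$ for $|i|<t$ and the matrices of $u^{2t}G$ and $v^{2t}G$.
The limit has rank at most $K$, which is the first inequality of \eqref{rows}.

For the second, take the matrix of $uF^{(\nu)}$ in the basis $\tau_\nu^{\omega(2i+1)/2}x^au^i$ of $\C[x,u]$,
for any choice of square root of $\tau_\nu$.
For the same reason, it converges to the block diagonal matrix made of
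the Hankel matrices $(G_{a+a',2i+1})$ for $0\le i<t$ and the matrix of $u^{2t+1}G$.
The analogous statement holds for $vF^{(\nu)}$, and \eqref{uv} gives the second inequality.

Now $G$ lies in the coordinate subspace of $E$ defined by $F_{a,b}=0$ for $a\ge n_b(G)$.
Since $a\equiv b\pmod 2$, an index $b$ contributes at most $(n_b(G)+1)/2$ to the dimension of this subspace if it is even,
and at most $n_b(G)/2$ if it is odd.
There are $2t-1$ even indices, and only finitely many coordinate subspaces. By \eqref{rows},
\[
\dim\Phi\le K-\frac{R+R'}{2}+t-\frac12 .
\]
Adding the bound $R$ for the image and using \eqref{jordan}, we find
\[
\dim\Sigma(d,K)\le K+\frac{K}{4t}+t-\frac12 .
\]
The choice $t=\lceil\sqrt K/2\rceil$ completes the proof.
\end{proof}

\section{Surfaces of arbitrary genus}
We now prove the upper bound.
\begin{thm}\label{main}
Let $M$ be a connected surface and $k\ge1$. Then $\delta(M,k)\le4k+5\sqrt k+5$.
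If $M$ is not closed, then $\delta(M,k)\le4k+5\sqrt k+3$.
\end{thm}

All cases will be deduced from one surface. Define a smooth even function on $\R$ by
\[
p(x)=\exp\Bigl(\frac{-1}{1-x^2}\Bigr)\cos\Bigl(\frac{x^2}{1-x^2}\Bigr)\quad(|x|<1),\qquad p(x)=0\quad(|x|\ge1).
\]
We have $|p|<1$ and $p(0)>0$. The zeros of $p$ in $(-1,1)$ are simple and accumulate at $\pm1$. Hence
\[
Y=\{(x,u,v)\in(-1,1)^3\mid uv=p(x)\}
\]
is a smooth surface with $Y=-Y$ and $0\notin Y$. Put $Z=Y/\pm1$.
For $0<\epsilon<1$, let $Y_\epsilon$ be the image of $Y$ under
$(x,u,v)\mapsto(\epsilon x,\epsilon^{2k+1}u,\epsilon^{2k+1}v)$.
Then $Y_\epsilon/\pm1$ is diffeomorphic to $Z$. Moreover, $Y_\epsilon\subset(-\epsilon,\epsilon)^3$, and on $Y_\epsilon$ we have
\begin{equation}\label{equation}
uv=p_\epsilon(x),\qquad\text{where } p_\epsilon(x)=\epsilon^{4k+2}p(x/\epsilon).
\end{equation}
The proof rests on two lemmas about the topology of $Z$ and one about the limit $\epsilon\to0$.

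\begin{lem}\label{topology}
The surface $Z$ is connected and non-orientable.
The complement of any compact subset of $Z$ contains infinitely many disjoint one-holed tori.
\end{lem}
\begin{proof}
Over the closed interval between two consecutive zeros of $p$ in $(-1,1)$, the points of $Y$ with $|u|=|v|$ form a smooth circle.
It lies in the plane $u=v$ or $u=-v$, according to the sign of $p$.
The circles over two adjacent intervals meet transversally in one point, and there are no other intersections.
Every component of a fibre of $x:Y\to(-1,1)$ meets this connected chain of circles, so $Y$ is connected.

The involution $-1$ reverses the orientation of $\R^3$ and preserves the function $uv-p(x)$.
So it reverses the orientation of $Y$, and $Z$ is non-orientable.
Finally, a regular neighbourhood of two adjacent circles is a one-holed torus.
We can choose infinitely many disjoint ones in the region $x>0$, tending to $x=1$, and this region embeds in $Z$.
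\end{proof}

\begin{lem}\label{universal}
Every connected surface which is not closed embeds in $Z$.
\end{lem}
\begin{proof}
After attaching an open collar to the boundary, we may assume that the surface $M$ is open.
It then has a proper Morse function which is bounded below and has no local maximum (see \cite[\S1]{Ph}).
Thus $M$ is the union of compact surfaces $\emptyset=M_0\subset M_1\subset\cdots$,
where $M_{j+1}$ is obtained from $M_j$ by adding a disc or a band, and then a collar.
We construct compatible embeddings of the $M_j$ in $Z$ such that the closure $C_j$ of $Z\setminus M_j$ is connected and non-orientable.
Their union is an injective local diffeomorphism, and hence an embedding of $M$.

Small discs and thin collars can be added without affecting the condition on $C_j$. Consider a band.
By Lemma \ref{topology}, $C_j$ is the connected sum of a connected non-orientable surface and two tori.
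Since $\R P^2\#T^2\cong\R P^2\#\R P^2\#\R P^2$,
the interior of $C_j$ contains a one-holed torus $T$ and two M\"obius bands $N_1,N_2$, all disjoint.
Join the two attaching intervals in $\partial C_j$ by an embedded arc which avoids $N_1\cup N_2$
and crosses some simple closed curve in $T$ exactly once.
If a thin strip along this arc does not have the required twisting, divert the arc once through $N_1$, which changes the twisting.
The strip is the desired band.
Its complement in $C_j$ is connected because of the curve in $T$, and non-orientable because it contains $N_2$.
\end{proof}

\begin{lem}\label{limit}
Let $\epsilon_n\to0$, and let $S_n\subset Y_{\epsilon_n}$ be sets of $k$ points.
Let $F_n$ be linear functionals on $P^+_{8k}$ which are non-negative on $C_n=C(Y_{\epsilon_n},S_n)$ and converge to $F$.
Then $F$ is induced by an even real local functional on $B$ which vanishes on $\m^{4k+1}$ and has rank at most $4k+2\sqrt{2k}+1$.
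\end{lem}
\begin{proof}
Extend $F_n$ and $F$ to $P_{8k}$ by zero on the monomials of odd degree.
For a linear form $\ell$, put
\[
Q_{n,\ell}=\prod_{s\in S_n}\bigl(\ell^2-\ell(s)^2\bigr)\in P^+_{2k}.
\]
This polynomial vanishes on $S_n$ and tends to $\ell^{2k}$.
If $\mu$ is a monomial of even degree with $2\le\deg\mu\le4k$, then $|\mu|\le\epsilon_n$ on $Y_{\epsilon_n}$,
so $Q_{n,\ell}^2\cdot(\epsilon_n\pm\mu)\in C_n$. It follows that
\[
|F_n(Q_{n,\ell}^2\,\mu)|\le\epsilon_nF_n(Q_{n,\ell}^2)\to0,
\]
and $F(\ell^{4k}\mu)=0$.
The powers $\ell^{4k}$ span the forms of degree $4k$, so $F$ vanishes on all monomials in $P_{8k}$ of degree greater than $4k$.
We extend $F$ to $\R[x,u,v]$ by zero on the remaining monomials.

Next we show that $F$ vanishes on the ideal $(uv)$.
Let $\eta_n$ be the maximum of $|p_{\epsilon_n}^{(j)}|$ over $\R$ and over $0\le j\le4k$. Then $\eta_n=O(\epsilon_n^2)$.
The monic polynomial $Q_{n,x}^2$ in the variable $x$ has $4k$ real roots, counted with multiplicity, all in $[-1,1]$.
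Let $H_n(x)$ be the Hermite interpolation polynomial of $p_{\epsilon_n}$ at these roots.
It has degree less than $4k$, and it is even by uniqueness.
Newton's formula shows that its coefficients are $O(\eta_n)$, and the remainder formula gives
\[
|p_{\epsilon_n}-H_n|\le\eta_nQ_{n,x}^2\quad\text{on }\R .
\]
By \eqref{equation}, for every monomial $\mu$ of even degree at most $4k-2$ we have
\[
\eta_nQ_{n,x}^2\pm(uv-H_n)\mu\in C_n .
\]
Applying $F_n$ and passing to the limit, we get $F(uv\mu)=0$.
For all other monomials $\mu$ this holds by parity or by degree.
So $F$ is an even local functional on $B$ which vanishes on $\m^{4k+1}$.

Finally, suppose that the form $F(fg)$ is negative definite on a subspace $W$ of dimension $2k+1$.
Since $\m^{4k+1}$ lies in the radical, we may assume $W\subset P_{4k}$.
Then $F_n(fg)$ is negative definite on $W$ for large $n$.
Some non-zero $g\in W$ vanishes on $S_n\cup(-S_n)$.
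The even part $(g(z)^2+g(-z)^2)/2$ of $g^2$ belongs to $C_n$, so $F_n(g^2)\ge0$, a contradiction.
Proposition \ref{rank} with $\kappa=2k$ now gives the bound on the rank.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Put
\[
K=\lfloor4k+2\sqrt{2k}+1\rfloor,\qquad N=\lfloor K+\sqrt K+\tfrac12\rfloor .
\]
As $\sqrt K\le2\sqrt k+1$ and $2\sqrt2+2<5$, we have $N\le4k+5\sqrt k+3$.
By Proposition \ref{dimension}, the complex cone $\Sigma(4k,K)$ has dimension at most $N$.
So $N$ general linear forms have no common zero on it except the origin.
They can be chosen real, since real forms are Zariski dense.
In other words, there is a subspace $V\subset P^+_{4k}$ spanned by $N$ polynomials
on which no non-zero element of $\Sigma(4k,K)$ vanishes identically.

We claim that $V$ is $k$-supporting on $Y_\epsilon$ for all small $\epsilon$.
If not, Lemma \ref{dual} gives $\epsilon_n\to0$, sets $S_n\subset Y_{\epsilon_n}$ of $k$ points,
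and non-zero functionals $F_n$ on $P^+_{8k}$ which vanish on $V$ and are non-negative on $C(Y_{\epsilon_n},S_n)$.
After normalising and passing to a subsequence, they converge to a non-zero functional $F$, which also vanishes on $V$.
By Lemma \ref{limit}, $F$ lies in $\Sigma(4k,K)$. This contradicts the choice of $V$.

Proposition \ref{sufficient} (1) now gives $\delta(Z,k)\le N$.
A $k$-neighbourly embedding restricts to a $k$-neighbourly embedding of any subsurface,
so $\delta(M,k)\le N$ by Lemma \ref{universal} when $M$ is not closed.
When $M$ is closed, the complement of a point embeds in $Z$ by the same lemma,
and Proposition \ref{sufficient} (2) gives $\delta(M,k)\le N+2$.
\end{proof}

\begin{cor}
On every compact connected surface there are at most $4k+5\sqrt k+6$ smooth functions
whose integrals distinguish each positive measure supported on at most $k$ points from all other finite positive Borel measures.
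\end{cor}
\begin{proof}
Take the constant function and the coordinates of the embedding given by Theorem \ref{main}.
Let $\sigma$ be supported on a set $S$ with $|S|\le k$, and let $\sigma'$ have the same integrals.
Integrating a non-negative affine function with zero locus $S$, we see that $\sigma'$ is supported on $S$.
The weights then agree by Proposition \ref{lower} (1).
\end{proof}

\begin{rem}
Our bounds determine the leading term of $\delta(M,k)$ for every connected surface, but not its exact value.
The error of order $\sqrt k$ enters twice, in Propositions \ref{rank} and \ref{dimension},
and we do not know whether $\delta(2,k)-4k$ is bounded.
Both propositions depend on the ring $B$ being two-dimensional,
and the argument gives no information on $\delta(n,k)$ for $n\ge3$.
Table \ref{summary} collects the bounds of this note.
\begin{table}[hbt]
\begin{tabular}{|l|c|c|}
\hline
connected surface $M$ & lower bound & upper bound\\ \hline
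not closed & $4k-\alpha(k)$ & $4k+5\sqrt k+3$\\
closed & $4k-\alpha(k)$ & $4k+5\sqrt k+5$\\
containing $k$ disjoint M\"obius bands & $4k$ & $4k+5\sqrt k+5$\\ \hline
\end{tabular}
\caption{Bounds for $\delta(M,k)$}\label{summary}
\end{table}
\end{rem}

\end{document}
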